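\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.2cm,top=2.5cm,right=2.2cm,bottom=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sm}{\mathbb S}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}

\title[Dimension-free jump and variation inequalities]{Dimension-free weak type $(1,1)$ jump and variation inequalities for general Ornstein--Uhlenbeck semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

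\begin{abstract}
We prove that the jump operators of order two and the $\rho$-variation operators, $\rho>2$, of a general Ornstein--Uhlenbeck semigroup are of weak type $(1,1)$ for the invariant measure, with constants that depend on the semigroup only through its angle of analyticity. In particular the constants are independent of the dimension for all symmetric Ornstein--Uhlenbeck semigroups and for the Euclidean heat semigroup. In infinite dimensions the inequalities hold exactly when the drift satisfies a sector condition. The proof combines an energy estimate with the semi-log-convexity of positive solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives dimension-free $L^1$ estimates for the jumps and the variation of general, possibly nonsymmetric, Ornstein--Uhlenbeck semigroups.

Let $Q$ and $B$ be real $d\times d$ matrices, with $Q$ symmetric positive definite and the spectrum of $B$ in the open left half-plane. For $0<t\le\infty$ let $\gamma_t$ be the centered Gaussian measure with covariance $Q_t=\int_0^te^{sB}Qe^{sB^*}ds$. The Ornstein--Uhlenbeck semigroup
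$$
\HH_tf(x)=\int_{\R^d}f(e^{tB}x-y)\,d\gamma_t(y),\quad x\in\R^d,\ t>0,
$$
has $\gamma_\infty$ as its invariant measure. Our estimates involve the single parameter
$$
\kappa=2\,\|Q^{-1/2}BQ_\infty Q^{-1/2}\|\ge1 .
$$
The semigroup is analytic and contractive on $L^2(\gamma_\infty)$ in the sector of angle $\arcsin(1/\kappa)$ (\cite{CFMP}). It is symmetric if and only if $\kappa=1$.

Given a complex function $\phi$ on $(0,\infty)$ and $\lambda>0$, let $N_\lambda(\phi)$ be the supremum of those $N$ for which there are $s_1<t_1\le s_2<\dots\le s_N<t_N$ with $|\phi(t_i)-\phi(s_i)|>\lambda$ for all $i$. The $\rho$-variation of $\phi$ is
$$
V_\rho(\phi)=\sup_{0<t_0<\dots<t_n}\Big(\sum_{i=1}^n|\phi(t_i)-\phi(t_{i-1})|^\rho\Big)^{1/\rho}.
$$
We write $N_\lambda(\HH f)(x)$ and $V_\rho(\HH f)(x)$ when $\phi(t)=\HH_tf(x)$, and $\HH_*f=\sup_{t>0}|\HH_tf|$.

The weak type $(1,1)$ of $\HH_*$ is due to Sj\"ogren \cite{Sj} for $Q=I$, $B=-I$, and to Casarino, Ciatti and Sj\"ogren \cite{CCS1} in general. The latter paper points to the infinite-dimensional case as a problem. Almeida, Betancor, Fari\~na, Quijano and Rodr\'{\i}guez-Mesa \cite{ABFQR} obtained the weak type $(1,1)$ of Littlewood--Paley functions and variation operators for integrals subordinated to $\HH_t$, and left open the variation of $\HH_t$ itself. That question was answered in \cite{CCS2}, and the stronger jump inequality was proved in \cite{CCS3}. These proofs separate a local region from a global one, and their constants depend on $d$, $Q$ and $B$.

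For $1<p<\infty$, dimension-free variation and jump inequalities come from abstract semigroup theory (\cite{LMX} and, in the symmetric case, \cite{MSZ}). Results at $p=1$ are recent. Dimension-free bounds for first order Riesz transforms were found by Ouyang, Spector and Stockdale \cite{OSS}; see \cite{GM} for the Gaussian case. For the maximal operator of the heat semigroup $\mathbb W_t=e^{t\Delta/2}$, Spector and Stockdale \cite{SS} obtained the bound $O(\log d)$. Wang, Yu, Zhang, Zhang and Zhao \cite{W} lowered it to $O(\log\log d)$, and showed that a uniform bound is equivalent to the weak type $(1,1)$ of the classical Ornstein--Uhlenbeck maximal operator in infinite dimensions. These works do not treat jumps, variation or nonsymmetric semigroups.

Our main result is the following.

\begin{thm}\label{T1}
There is a constant $C$, depending only on $\kappa$, such that
$$
\sup_{\lambda>0}\big\|\lambda\,N_\lambda(\HH f)^{1/2}\big\|_{L^{1,\infty}(\R^d,\gamma_\infty)}\le C\|f\|_{L^1(\R^d,\gamma_\infty)},\quad f\in L^1(\R^d,\gamma_\infty).
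$$
\end{thm}

The exponent $1/2$ cannot be increased, even in a fixed dimension (\cite{CCS4}).

Let us describe the proof. For $f\ge0$ the function $g_t=\HH_tf/(1+\HH_tf)$ is a bounded supersolution whose total Dirichlet energy is at most $\|f\|_1$. We test its differential inequality against a function built from the downward jumps of $g$. The energy of this test function reduces to a sum, over dyadic time intervals, of interactions between their two halves. Estimating each scale separately would lose a factor equal to the number of scales.

Proposition \ref{P} shows that convexity removes this loss. To prove it we follow a random branch of the dyadic tree and shift the underlying diffusion in two opposite directions. The shift first creates a large likelihood ratio and then cancels most of it. By convexity one of the two shifted paths still meets a jump, and comparing the masses carried by the three paths gives a self-improving inequality. Shifting a path by a multiple of its F\"ollmer drift in order to exploit semi-log-convexity is an idea of Eldan and Lee \cite{EL} and Lehec \cite{Leh}. The random branch is a version of the size-biased spine of \cite{LPP}.

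For $\nu>0$ consider, as in \cite{ABFQR}, the subordinated integrals
$$
P_t^\nu f=\frac{t^{2\nu}}{4^\nu\Gamma(\nu)}\int_0^\infty e^{-t^2/4u}\,\HH_uf\,\frac{du}{u^{\nu+1}} .
$$

\begin{thm}\label{T2}
Let $\rho>2$, $\nu>0$ and $k\ge0$ an integer. The operators $\HH_*$, $f\mapsto V_\rho(\HH f)$ and $f\mapsto V_\rho(\{t^k\partial_t^kP_t^\nu f\}_{t>0})$ map $L^1(\R^d,\gamma_\infty)$ into $L^{1,\infty}(\R^d,\gamma_\infty)$, with bounds depending only on $\kappa$, $\rho$, $\nu$ and $k$. These assertions and Theorem \ref{T1} also hold for $\{\mathbb W_t\}_{t>0}$ and Lebesgue measure, with bounds independent of $d$.
\end{thm}

The dependence on $\kappa$ cannot be removed, and this leads to a characterization in infinite dimensions. Let $\{e^{-tA}\}_{t\ge0}$ be a strongly continuous contraction semigroup on a real separable Hilbert space $H$. Let $\HH_t=\Gamma(e^{-tA})$ be its second quantization on the Gaussian space $(\Omega,\gamma)$ over $H$, that is, the Markov operator acting as $(e^{-tA})^{\otimes n}$ on the $n$-th Wiener chaos. Let $\kappa\in[1,\infty]$ be the least constant such that
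$$
|\langle Ah,h\rangle|\le\kappa\operatorname{Re}\langle Ah,h\rangle
$$
on the complexified domain of $A$, with $\kappa=\infty$ if there is none. The semigroups above are of this form, with the same $\kappa$. The condition $\kappa<\infty$ is the usual criterion for analyticity (\cite{GvN}). In this setting we restrict $t$ to rational values.

\begin{thm}\label{T3}
If $\kappa<\infty$, the estimates for $N_\lambda(\HH f)$, $V_\rho(\HH f)$ and $\HH_*f$ in Theorems \ref{T1} and \ref{T2} hold on $(\Omega,\gamma)$. In all cases $\|\HH_*\|_{L^1\to L^{1,\infty}}\ge c\,\kappa^{1/3}$ with an absolute constant $c>0$. Each of the three weak type inequalities holds if and only if $\kappa<\infty$.
\end{thm}

The proof of Theorem \ref{T1} occupies Sections \ref{S2} and \ref{S3}. Sections \ref{S4} and \ref{S5} contain the proofs of Theorems \ref{T2} and \ref{T3}.

The letters $c$ and $C$ stand for positive constants, not always the same, which depend at most on $\kappa$ unless we say otherwise.

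\section{Proof of Theorem \ref{T1}: an estimate on dyadic trees}\label{S2}

\subsection{About the Mehler formula}
The change of variables $x\mapsto Q_\infty^{-1/2}x$ turns $\gamma_\infty$ into the standard Gaussian measure $\gamma$ and gives
$$
\HH_tf(x)=\int f(e^{-tA}x+\Sigma_t^{1/2}z)\,d\gamma(z),\qquad A=-Q_\infty^{-1/2}BQ_\infty^{1/2},\quad\Sigma_t=I-e^{-tA}e^{-tA^*}.
$$
Norms and inner products of functions will refer to $\gamma$. The matrix $A_0=(A+A^*)/2$ is positive definite. With $|v|_0=|A_0^{1/2}v|$ we have $|\langle Av,w\rangle|\le\kappa|v|_0|w|_0$. Put $\nabla_0=A_0^{1/2}\nabla$ and $\DD(h)=\|\nabla_0h\|_2^2$. The generator $-\LL$ of $\HH_t$ satisfies $\langle\LL h,\phi\rangle=\int\langle\nabla h,A\nabla\phi\rangle\,d\gamma$. Hence
\begin{equation}\label{form}
\langle\LL h,h\rangle=\DD(h),\qquad \LL h=\nabla_0^*V\ \text{ with }\ |V|\le\kappa|\nabla_0h|.
\end{equation}
The adjoint semigroup corresponds to $A^*$. We denote by $T_t=e^{-t\LL_0}$ the symmetric semigroup corresponding to $A_0$.

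If $(A+z)v=w$, then $\langle Av,v\rangle+z|v-w/z|^2=\langle Av,w/z\rangle$. Since $|\arg\langle Av,v\rangle|\le\arccos(1/\kappa)$, we get $|v|_0\le C|w|_0/|z|$ for $|\arg z|\le\frac\pi2+\frac12\arcsin(1/\kappa)$. The Cauchy formula yields $|e^{-tA}w|_0\le C|w|_0$, and the same holds for $A^*$. Consequently
$$
\langle\Sigma_tw,w\rangle=2\int_0^t|e^{-sA^*}w|_0^2\,ds\ge ct\,|e^{-tA^*}w|_0^2,\qquad\text{so}\qquad\|\Sigma_t^{-1/2}e^{-tA}A_0^{1/2}\|\le Ct^{-1/2}.
$$
Differentiating the Mehler formula gives $\nabla\HH_th=e^{-tA^*}\HH_t\nabla h$, and also $\|\nabla_0\HH_t^*\phi\|_{p'}\le C_pt^{-1/2}\|\phi\|_{p'}$ for $1<p'\le\infty$. Using duality in the second estimate we obtain
\begin{equation}\label{grad}
\DD(\HH_th)\le C\DD(h),\qquad\|\HH_t\nabla_0^*V\|_p\le Ct^{-1/2}\|V\|_p,\quad p=1,2,4.
\end{equation}
For $f\ge0$, the function $\HH_tf(x)\exp(|\Sigma_t^{-1/2}e^{-tA}x|^2/2)$ is a mixture of exponentials of linear forms, so it is log-convex. Thus
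\begin{equation}\label{conv}
\HH_tf(y+\xi)\,\HH_tf(y-\xi)\ge\HH_tf(y)^2\exp\big(-C|A_0^{-1/2}\xi|^2/t\big).
\end{equation}

Let $X$ be the stationary solution of $dX=-A_0X\,ds+(2A_0)^{1/2}dW$, where $W$ is a Brownian motion. Its transition semigroup is $T_t$. Pisier's inequality \cite[Theorem 2.2]{Pi} states that $\E\Psi(h(z)-\E h(z))\le\E\Psi(\frac\pi2\langle\nabla h(z),z'\rangle)$ for convex $\Psi$, Lipschitz $h$ and independent standard Gaussian vectors $z,z'$. We apply it conditionally on $X_{-\tau}$ and use $I-e^{-2\tau A_0}\le2\tau A_0$. With $\mathsf n$ a standard normal variable, we get
\begin{equation}\label{pis}
\E\big(|h(X_0)-T_\tau h(X_{-\tau})|-\eta\big)_+\le\int\E\big(3\sqrt\tau\,|\nabla_0h|\,|\mathsf n|-\eta\big)_+d\gamma,\quad\tau,\eta>0.
\end{equation}

\subsection{About the interaction of sibling intervals}
Let $\mathcal T$ consist of a dyadic interval $I_*$ and its dyadic subintervals down to a fixed generation, whose members are called leaves. The children of $I$ are $I'$ and $I''$. Terms involving children of a leaf are understood to be zero. Let $\mathcal F_s$ be generated by $X$ on $[-|I_*|,s]$.

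\begin{prop}\label{P}
Let $\Phi_I:\R^d\to\R$ and $Y_I:\R^d\to[0,1]$, $I\in\mathcal T$, be Borel functions, and put $G_I=\E[Y_I(X_0)|\mathcal F_{-|I|}]$. Assume that, for some $C_0,M>0$:
\begin{itemize}
\item[(H1)] $\Phi_I=\max\{\Phi_{I'},\Phi_{I''}\}$ if $I$ is not a leaf, and $\max_\pm\Phi_I(y\pm\xi)\ge\Phi_I(y)-C_0|A_0^{-1/2}\xi|^2/|I_*|$ for all $I,y,\xi$.
\item[(H2)] For each $\eta\in(0,1]$ there are $Y_I^\eta:\R^d\to[0,1]$ with $|Y_I^\eta-Y_I|\le\eta$ such that $\sum_I\E\alpha_I^\eta\le M\eta^{-2}$, where
$$
\alpha_I^\eta=\max_{J=I',I''}(Y_J^\eta-Y_I^\eta)_+(X_0)+\big(|Y_I(X_0)-G_I|-\eta\big)_+ .
$$
\item[(H3)] $\sum_{I\text{ leaf}}\gamma(\Phi_I>3/2,\ Y_I<1/2)\le M$.
\end{itemize}
Put $O_I'=\{\Phi_{I'}>2,\ Y_I=0\}$ and $O_I''=\{\Phi_{I''}>2,\ Y_I=0\}$. Then
$$
\sum_{I\text{ not a leaf}}\langle\one_{O_I'},T_{|I|}\one_{O_I''}\rangle\le CM,
$$
where $C$ depends only on $C_0$.
\end{prop}

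The proof takes the rest of this section. We use a large number $l_0=l_0(C_0)$. Until its value is fixed, constants depend only on $C_0$ and not on $l_0$.

\subsubsection{About the martingales on the tree}
Attach to $I$ the time interval $e_I=[-|I|,-|I|/2]$. A tree process $V$ is a family of continuous adapted processes $V_I$ on $e_I$, with initial values $V_I^\circ$ and final values $V_I^\bullet$. We write
$$
\partial V_I=V_I^\bullet-V_{I'}^\circ-V_{I''}^\circ,\qquad\Sm\!\int=\sum_I\E\int_{e_I},\qquad\|b\|=\sum_I\E|b_I|,
$$
the last for any family $b$ of random variables. Telescoping gives
\begin{equation}\label{tel}
\sum_I\E\,\partial V_I=\E V_{I_*}^\circ+\sum_I\E(V_I^\bullet-V_I^\circ).
\end{equation}

For integers $k\ge0$ let $\eta_k=\frac1{100}(k+1)^{-2}$ and $a_k=10\sum_{j<k}\eta_j<1/6$. Let $\chi_k$ equal $1$ on $(-\infty,a_k+\eta_k]$, vanish on $[a_k+2\eta_k,\infty)$, and be affine in between. With $\varepsilon=\min\{1,M/\#\mathcal T\}$ define
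$$
F_I^k=\max\big\{\varepsilon,\ \one_{\{\Phi_I>2-a_k\}}\chi_k(Y_I^{\eta_k})\big\},\qquad\pi_I^k(s)=e^{-l_0-k}\,\E[F_I^k(X_0)|\mathcal F_s].
$$
Note that
\begin{equation}\label{sand}
\one_{\{\Phi_I>2-a_k,\ Y_I\le a_k\}}\le F_I^k\le\max\big\{\varepsilon,\one_{\{\Phi_I>2-a_k,\ Y_I<a_k+3\eta_k\}}\big\}.
\end{equation}
If $J$ is a child with $\Phi_J=\Phi_I$, then $(F_I^k-F_J^k)(X_0)\le\alpha_I^{\eta_k}/\eta_k$. Using (H3) for the leaves, we get $\|(\partial\pi^k)_+\|\le Ce^{-k}\eta_k^{-3}M$. Hence, by \eqref{tel},
\begin{equation}\label{def}
\E(\pi^k_{I_*})^\circ+\|\partial\pi^k\|\le CM\quad\text{for all }k.
\end{equation}
For $l>0$ set
$$
\NN(k,l)=\Sm\!\int\one_{\{\pi^k>e^{-l}\}}\,\pi^k\,d\langle\log\pi^k\rangle,\qquad\mathcal S=\sup_{k,l}e^{-l^{3/4}}\NN(k,l).
$$
It\^o's formula for $x\log x$ shows that $\NN(k,l)\le\#\mathcal T$, so $\mathcal S<\infty$. We shall prove that
\begin{equation}\label{goal}
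\mathcal S\le CM.
\end{equation}

This implies the proposition. Indeed, $\Sm\int d\langle\pi^0\rangle\le\sum_{l\ge1}e^{1-l}\NN(0,l)\le CM$. Then \eqref{tel} for $(\pi^0)^2$ and \eqref{def} give
$$
e^{-2l_0}\sum_I\langle F_{I'}^0,T_{|I|}F_{I''}^0\rangle=\sum_I\E\,(\pi^0_{I'})^\circ(\pi^0_{I''})^\circ\le CM.
$$
It remains to use (H2) and the inequality $\one_{O_I'}\le F_{I'}^0+100(Y_{I'}^{\eta_0}-Y_I^{\eta_0})_+$, with its analogue for $I''$.

Since $\NN(k,l)=0$ for $l\le l_0+k$, we fix $k$ and $l>l_0+k$. Write $\pi=\pi^k$ and
\begin{gather*}
K=l^{10},\qquad \frac1q=1-\frac1K,\qquad m=\frac45\,l^{3/4},\qquad\Delta=l+m+\frac{\sqrt l}2,\\
\Lambda=e^{m+2\sqrt l},\qquad l_1=l-\sqrt l,\qquad l_2=2.1\,l,\qquad\mu=\frac{\eta_k}{10K}.
\end{gather*}
Let $\fa$ be the quadratic variation of $\log\pi$ accumulated over the successive $e_I$ from the root. It is continuous along every branch and will serve as a clock.

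\subsubsection{About the error terms}
We collect all errors in a single process $U$. Put
$$
\psi_I(s)=\mathbb P\big(|Y_I(X_0)-G_I|>\eta_k\,\big|\,\mathcal F_s\big),\qquad\hat\pi=\pi^{k+1}+\psi .
$$
By (H2) and \eqref{def}, $\|\psi^\bullet\|+\|\partial\hat\pi\|\le C\mu^{-3}M$.

For $e^{-l_2}\le\lambda\le1$ let $\theta_\lambda(x)=((x-\lambda)_+^2/x)^q$, $0<x\le1$. The function $\theta_\lambda^{1/q}$ is convex. The function $\theta_\lambda$ is superadditive and uniformly Lipschitz, and
\begin{equation}\label{theta}
0\le\theta_\lambda''(x)\le Cx^{-1}\one_{\{x>\lambda\}},\qquad\theta_\lambda(x)\ge x/8\quad\text{if }x\ge2\lambda.
\end{equation}
Let $\theta^1=\theta_{e^{-l_1}}(\pi)$ and $\theta^2=\theta_{e^{-l_2}}(\pi^{k+1})$. We have $\partial\theta^1\ge-C|\partial\pi|$, and similarly for $\theta^2$. So \eqref{tel} and It\^o's formula give $\|\partial\theta^1\|\le C(M+\NN(k,l_1))$ and $\|\partial\theta^2\|\le C(M+\NN(k+1,l_2))$. Define
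$$
\fd_I=\Lambda\Big(\varepsilon+\psi_I^\bullet+|\partial\hat\pi_I|+\mu^{-1}\E[\alpha_I^\mu|\mathcal F_{-|I|/2}]\Big)+|\partial\theta_I^1|+e^{-m}|\partial\theta_I^2| .
$$
Then
\begin{equation}\label{dsum}
\|\fd\|\le C\big(\Lambda\mu^{-3}M+\NN(k,l_1)+e^{-m}\NN(k+1,l_2)\big).
\end{equation}
Starting from the leaves, define
$$
U_I^\bullet=\min\{\Lambda,\ \fd_I+U_{I'}^\circ+U_{I''}^\circ\},\qquad U_I(s)=\E\big[(U_I^\bullet)^{1/q}\big|\mathcal F_s\big]^q .
$$
The processes $(\theta^i)^{1/q}$ are submartingales on each $e_I$, and $\psi^{1/q}\ge\psi$. Induction from the leaves therefore gives
\begin{equation}\label{obst}
U\ge\max\{\Lambda\varepsilon,\ \Lambda\psi^q,\ \theta^1,\ e^{-m}\theta^2\}.
\end{equation}
The drift of $U$ is $(2K)^{-1}U\,d\langle\log U\rangle$, and $\partial U\le\fd$. By \eqref{tel},
\begin{equation}\label{Uen}
\E U_{I_*}^\circ+\|\partial U\|+K^{-1}\,\Sm\!\int U\,d\langle\log U\rangle\le C\|\fd\|.
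\end{equation}
We claim that
\begin{equation}\label{occ}
\Sm\!\int\one_{\{\pi\ge e^{-3K},\ U\ge e^{-K}\pi\}}\min\{\pi,U\}\,d\fa\le CK^2(\|\fd\|+M).
\end{equation}
The function $\Psi(x,y)=xy/(x+y)$ is superadditive, its partial derivatives lie in $[0,1]$, and its second order It\^o term is $-x^2y^2(x+y)^{-3}d\langle\log(y/x)\rangle$. For $j\in\mathbb Z$ the process $V=\Psi(e^j\pi,U)$ thus satisfies $\partial V\ge-e^j|\partial\pi|-|\partial U|$. From \eqref{tel}, \eqref{def} and \eqref{Uen} we obtain
$$
\Sm\!\int\one_{\{e^j\le U/\pi<e^{j+1}\}}U\,d\langle\log(U/\pi)\rangle\le C(\|\fd\|+e^jM).
$$
Since $d\fa\le2\,d\langle\log(U/\pi)\rangle+2\,d\langle\log U\rangle$, the part of \eqref{occ} where $e^j\le U/\pi<e^{j+1}$ is at most $CK(\|\fd\|+M)$. Only $-K-1\le j\le4K$ can occur, and \eqref{occ} follows.

\subsubsection{About the random branch}
For $a>0$ let $\Sm_a[V]=\sum_I\E[V_I(\sigma_a);\ \fa_I^\circ<a\le\fa_I^\bullet]$, where $\sigma_a$ is the first time in $e_I$ at which $\fa=a$. Then $\int_0^\infty\Sm_a[V]\,da=\Sm\int V\,d\fa$.

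Fix $a$ and $I_0$, and condition on $\mathcal F_{\sigma_a}$ on the event $\fa_{I_0}^\circ<a\le\fa_{I_0}^\bullet$. Denote by $\pi_0$ and $U_0$ the values of $\pi$ and $U$ at this moment. From there we follow a random branch. At the end of $e_I$ it passes to the child $J$ with probability
$$
r_J=\pi_J^\circ/\max\{\pi_I^\bullet,\ \pi_{I'}^\circ+\pi_{I''}^\circ\},
$$
and it is killed with the remaining probability. We run it until $v=\fa-a$ reaches $2K$, and denote by $\dagger$ the event that it is killed earlier.

Write $d\pi=\pi\,D\cdot dW$ on each $e_I$. Let $\MM$ be the stochastic exponential of $\int D\cdot dW$ along the branch, started at $\sigma_a$. Let $\QQ$ be the probability obtained by weighting the joint law of path and branch with the final value of $\MM$. By Girsanov's theorem and a time change,
$$
\int D\cdot dW=v+\beta_v,\qquad\log\MM=\frac v2+\beta_v,
$$
where $\beta$ is a real Brownian motion under $\QQ$. Put $\varphi=\pi_0\MM\prod r_J$, the product running over the choices made so far. The ratio $\pi/\varphi$ is constant on each $e_I$ and does not decrease at a branching, so $\varphi\le\pi$. Let $E$ be the event that $v$ reaches $K$ and that $\varphi>e^{-l}/2$ at that moment.

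Regard $\varphi$ as defined on all descendants of $I_0$. It is a martingale on each $e_I$, and $\Sm_a[\pi\,\QQ(E)]=\Sm_{a+K}[\varphi\one_{\{\varphi>e^{-l}/2\}}]$. At the end of $e_I$, the sum of $\pi-\varphi$ over the children exceeds its previous value by at most $|\partial\pi_I|$. The mass of $\varphi$ killed there is also at most $|\partial\pi_I|$. Thus both $\Sm_{a+K}[\pi-\varphi]$ and $\Sm_a[\pi\,\QQ(\dagger)]$ are bounded by $\sum_I\E[|\partial\pi_I|;\ a\le\fa_I^\bullet<a+2K]$. Moreover $\Sm_a[\pi]\le CM$ by \eqref{def}, and $\pi\one_{\{\pi>e^{-l}\}}\le2\varphi\one_{\{\varphi>e^{-l}/2\}}+2(\pi-\varphi)$. Integrating in $a$ gives
\begin{equation}\label{red}
\NN(k,l)\le2\int_0^\infty\Sm_a[\pi\,\QQ(E)]\,da+CKM,\qquad\int_0^\infty\Sm_a[\pi\,\QQ(\dagger)]\,da\le CKM.
\end{equation}

The key estimate, proved in \S\ref{key}, is
\begin{equation}\label{keyest}
\QQ(E)\le C\big((U_0/\pi_0)^{1/q}+\QQ(\dagger)+e^{-cl^8}\big)\qquad\text{if }\pi_0\ge e^{-3K}.
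\end{equation}
Assume it for the moment. If $U_0\ge e^{-K}\pi_0$, then $\min\{1,(U_0/\pi_0)^{1/q}\}\le e\min\{1,U_0/\pi_0\}$, and \eqref{occ} applies. Otherwise $(U_0/\pi_0)^{1/q}\le e^{-K/2}$. If $\pi_0=e^{-L}$ with $L>3K$, then $E$ forces $\beta_K>L/2$, so $\QQ(E)\le e^{-L/4}$. As $K^{3/4}=l^{15/2}$, these exponentially small terms contribute to \eqref{red} at most
$$
Ce^{-cl^8}\NN(k,3K+1)+C\sum_{L\ge1}e^{-L/4}\NN(k,L)\le C\mathcal S.
$$
Using \eqref{dsum} we conclude that
$$
\NN(k,l)\le CK^2\big(\Lambda\mu^{-3}M+\NN(k,l_1)+e^{-m}\NN(k+1,l_2)\big)+C\mathcal S.
$$
Now $\mu^{-1}\le Cl^{12}$, $l_1^{3/4}\le l^{3/4}-\frac34l^{1/4}$ and $l_2^{3/4}-m\le0.95\,l^{3/4}$. If $l_0$ is large, then $e^{-l^{3/4}}\NN(k,l)\le CM+\mathcal S/2$. Taking the supremum proves \eqref{goal}.

\subsubsection{About the shifted paths}\label{key}
We now prove \eqref{keyest}. Along the branch let $\zeta=\frac\Delta KD$ while $v<K$, and $\zeta=-\frac{\Delta-m}KD$ while $K\le v<2K$. Starting from zero at $\sigma_a$, define
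$$
dZ=\zeta\cdot dW,\qquad d\xi=-A_0\xi\,ds+(2A_0)^{1/2}\zeta\,ds .
$$
Then
\begin{equation}\label{small}
\langle Z\rangle\le2\Delta^2/K\le8l^{-8},\qquad|A_0^{-1/2}\xi|^2\le2|I_*|\langle Z\rangle\le16|I_*|\,l^{-8}.
\end{equation}
For $\iota\in\{0,+1,-1\}$ put
$$
X^\iota=X+\iota\xi,\qquad\MM^\iota=\MM\,e^{\iota Z+\iota^2\langle Z\rangle/2},\qquad\varphi^\iota=\pi_0\MM^\iota\prod r_J .
$$
Let $\mathbf P^\iota$ have density $1/\MM^\iota$ with respect to $\QQ$. Under $\mathbf P^\iota$ the process $X^\iota$ solves the equation of $X$, driven by a Brownian motion of the filtration generated by path and branch. The branching probabilities remain $r_J$, computed from $X$.

A superscript $\iota$ on $U$, $\fd$, $\hat\pi$ or $G$ means that this functional is evaluated on the path $X^\iota$, along the same branch. These evaluations are well defined by absolute continuity. A martingale on $e_I$, evaluated on $X^\iota$ and divided by $\MM^\iota$, is a $\QQ$-martingale.

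{\bf (i)} \emph{Stopping.} Let $\delta=10^{-3}$. We interrupt the construction as soon as $|\beta_v|\ge K/(12l)$, or $U^\iota\ge\delta\varphi^\iota$ for some $\iota$. The two sides of a branching time count as different moments. We may assume $U_0<\delta\pi_0$, since otherwise \eqref{keyest} is trivial.

An interruption of the first kind has probability at most $Ce^{-cl^8}$. Up to the interruption we have $\MM^\iota\le e^{2K}$ and $\varphi^\iota\le e^{\Delta+1}\varphi$, and
\begin{equation}\label{ratio}
|\log(\varphi^\pm/\varphi)\mp\Delta|\le1\ \text{ when }v=K,\qquad|\log(\varphi^\pm/\varphi)\mp m|\le1\ \text{ when }v=2K .
\end{equation}
Before it, $\theta^1\le U<\delta\pi$, so $\varphi\le\pi<2e^{-l_1}$ by \eqref{theta}. Hence $\varphi^\iota\le\Lambda$ and
\begin{equation}\label{cap}
U^\iota<\delta\Lambda .
\end{equation}
In particular the truncation at $\Lambda$ in the definition of $U$ is inactive.

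The process $R^\iota=(U^\iota/\varphi^\iota)^{1/q}(\MM^\iota)^{-1/K}$ is a $\QQ$-martingale on each $e_I$. At a branching, H\"older's inequality shows that its conditional expectation is multiplied by
$$
\sum_Jr_J^{1/K}(U_J^\iota/U_I^\iota)^{1/q}\le(1-\fd_I^\iota/U_I^\iota)^{1/q}\le1-\fd_I^\iota/(2U_I^\iota).
$$
So $R^\iota$ is a supermartingale up to the interruption, starting at $(U_0/\pi_0)^{1/q}$. Before the interruption $R^\iota\ge e^{-2}U^\iota/\varphi^\iota$. It follows that
\begin{equation}\label{sup}
\QQ(\text{interruption of the second kind})+\E_\QQ\sum_I\sum_\pm\frac{\fd_I^\pm}{\varphi^\pm}\le C(U_0/\pi_0)^{1/q}.
\end{equation}
Here the sum runs over the intervals whose final time is reached without interruption, and $\varphi^\pm$ is taken at that time.

{\bf (ii)} \emph{The values $G^\pm$ stay low.} We have $G_{I_0}\le a_k+4\eta_k$. Otherwise \eqref{sand} would give $\pi_0\le\varepsilon+\psi$ at the start. By \eqref{obst} and $\pi_0\ge e^{-3K}$ we would then have $U_0\ge\Lambda(\pi_0/2)^q\ge\pi_0$. We claim that
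\begin{equation}\label{low}
\QQ\big(\text{the branch enters, without interruption, some }J\text{ with }G_J^\pm>a_k+9\eta_k\big)\le e^{-K}.
\end{equation}
Work under $\mathbf P^\pm$ and omit the superscripts. By the definition of $\alpha^\mu$, for $J\subsetneq I$,
\begin{equation}\label{rise}
G_J\le G_I+3\mu+\sum_{J\subsetneq L\subseteq I}\E[\alpha_L^\mu|\mathcal F_{-|J|}].
\end{equation}
Along the branch $U^{1/q}$ is a martingale on each $e_L$. By \eqref{cap} it decreases at the end of $e_L$ by at least $\frac12(\delta\Lambda)^{-1/K}\fd_L$. Therefore, from any uninterrupted moment in $e_I$, the expected sum of the $\fd_L$ collected before the interruption is at most $2\delta\Lambda$.

The sum of $\E[\alpha_L^\mu|\mathcal F_s]$ over the intervals $L$ so collected by time $s$ is thus a nonnegative submartingale with expectation at most $2\delta\mu$. By Doob's inequality and \eqref{rise}, the conditional probability of later entering some $J$ with $G_J>G_I+4\mu$ is at most $1/2$. Also, one step raises $G$ by at most $4\mu$, because $\fd<\Lambda$. So each of these successive rises is at most $8\mu$, and a total rise of $5\eta_k=50K\mu$ requires at least $6K$ of them. Its $\mathbf P^\pm$-probability is at most $2^{-6K}$. Since $\MM^\pm\le e^{2K}$, \eqref{low} follows.

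{\bf (iii)} \emph{Convexity.} Consider
$$
\Theta=e^m\hat\pi^+/\varphi^++e^{-m}\hat\pi^-/\varphi^- .
$$
This is a nonnegative $\QQ$-martingale on each $e_I$. At a branching its conditional expectation increases by at most $\sum_\pm e^m|\partial\hat\pi_I^\pm|/\varphi^\pm\le\sum_\pm\fd_I^\pm/\varphi^\pm$.

Suppose that $v=K$ is reached without interruption and that $E$ occurs. By \eqref{ratio}, $\varphi^\pm\ge\frac12e^{-l\pm\Delta-1}$. As $\hat\pi\le2$, the first term of $\Theta$ is at most $4e^{1-\sqrt l/2}\le\delta$. By \eqref{theta} and \eqref{obst}, each of $\pi^{k+1}$ and $\psi$ is at most $\max\{2e^{-l_2},8e^mU\}$. So the second term is at most $16\delta+8e^{1-l/10+\sqrt l/2}$. Hence
\begin{equation}\label{Th1}
\Theta\le18\delta\quad\text{when }v=K.
\end{equation}

Suppose next that $v=2K$ is reached without interruption, at a time $s\in e_J$, and that $G_J^\pm\le a_k+9\eta_k$ for both signs. Put $\xi'=e^{sA_0}\xi$, and recall that $s<0$. Since $l\ge k+1$ is large, $16C_0l^{-8}\le10\eta_k$. Then (H1), \eqref{small} and \eqref{sand} give
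$$
F_J^k(y)\le\sum_\pm\big(F_J^{k+1}+\one_{\{Y_J>a_{k+1}\}}\big)(y\pm\xi'),\quad y\in\R^d.
$$
Integrate against the law of $X_0$ given $X_s$. Its translates by $\pm\xi'$ are the laws corresponding to the starting points $X_s^\pm$, so $\varphi\le\pi\le e(\hat\pi^++\hat\pi^-)$. By \eqref{ratio},
\begin{equation}\label{Th2}
\Theta\ge e^{-2}\quad\text{when }v=2K.
\end{equation}

Let $E'$ be the part of $E$ with no killing, no interruption and neither of the events in \eqref{low}. Optional stopping from the moment $v=K$, together with \eqref{sup}, \eqref{Th1} and \eqref{Th2}, gives
$$
e^{-2}\QQ(E')\le18\delta\,\QQ(E)+C(U_0/\pi_0)^{1/q}.
$$
We have shown that $\QQ(E\setminus E')$ is bounded by the right-hand side of \eqref{keyest}. Since $18e^2\delta<1/2$, \eqref{keyest} follows. This completes the proof of Proposition \ref{P}.

\section{Proof of Theorem \ref{T1}: the number of jumps}\label{S3}

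\subsection{About the truncated solution}
Let $0\le f\in C_c^\infty(\R^d)$, $f\not\equiv0$. Put $u_t=\HH_tf$ and $g_t=u_t/(1+u_t)$. Then
$$
\partial_tg+\LL g=2(1+u)^{-3}|\nabla_0u|^2\ge2|\nabla_0g|^2 .
$$
So $\|g_t\|_1$ is nondecreasing and at most $\|f\|_1$, and
\begin{equation}\label{en}
g_t\ge\HH_{t-s}g_s\quad(s<t),\qquad\int_0^\infty\DD(g_t)\,dt\le\|f\|_1 .
\end{equation}
Since $g$ is an increasing Lipschitz function of $\log u$, \eqref{conv} gives
\begin{equation}\label{mid}
\max_\pm g_t(y\pm\xi)\ge g_t(y)-C|A_0^{-1/2}\xi|^2/t .
\end{equation}

Let $N_\epsilon^\downarrow(y)$ be defined as $N_\epsilon$ for the function $t\mapsto g_t(y)$, counting only pairs $s<t$ with $g_s(y)-g_t(y)>\epsilon$. Put
$$
\mathcal V=\|f\|_1+\sup_{0<\epsilon<1}\epsilon^2\int N_\epsilon^\downarrow\,d\gamma .
$$
This is finite because $\int_0^\infty\|\HH_t\LL f\|_1dt<\infty$. We shall prove that
\begin{equation}\label{main}
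\mathcal V\le C\|f\|_1 .
\end{equation}

For $0<\eta\le1$ and fixed $y$, set $t_0=\infty$ and $t_{i+1}=\sup\{t<t_i:|g_t-g_{t_i}|\ge\eta\}$, stopping with $t_{i+1}=0$ when this set is empty. Put $g_t^\eta=g_{t_i}$ for $t_{i+1}<t\le t_i$. This is a step function with jumps $\pm\eta$, and $|g^\eta-g|\le\eta$. Its upward variation exceeds its downward variation by at most $g_\infty\le\|f\|_1$. So its total variation in $t$ satisfies $\TV(g^\eta)\le2\eta N_{\eta/2}^\downarrow+\|f\|_1$, and
\begin{equation}\label{tv}
\int\TV(g^\eta)\,d\gamma\le8\mathcal V/\eta .
\end{equation}

Let us see that \eqref{main} suffices. We have $N_{4\eta}(g)\le\TV(g^\eta)/(2\eta)$ and $\sup_tg_t\le\|f\|_1+\frac18+\TV(g^{1/8})$. On the set $\{\HH_*f\le1\}=\{\sup_tg_t\le1/2\}$ we also have $N_\lambda(u)\le N_{\lambda/4}(g)$. Therefore
\begin{equation}\label{fin}
\gamma(\HH_*f>1)+\lambda^2\int_{\{\HH_*f\le1\}}N_\lambda(\HH f)\,d\gamma\le C\|f\|_1,\quad\lambda>0.
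\end{equation}
Chebyshev's inequality and homogeneity give Theorem \ref{T1} for our $f$.

For fixed $t$ and $x$ the kernel of $\HH_t$ with respect to $\gamma$ is bounded, so convergence of $f$ in $L^1$ implies pointwise convergence of $\HH_tf(x)$. The functionals $N_\lambda$, $V_\rho$ and $\sup_t|\cdot|$ are lower semicontinuous under pointwise convergence. Fatou's lemma thus extends the estimate to $0\le f\in L^1$. A complex $f$ is split into four nonnegative parts.

\subsection{About the time averages}
Fix $0<\epsilon<1$ and a power of two $\varrho\in(\epsilon/8,\epsilon/4]$. Divide each $[2^j,2^{j+1})$, $j\in\mathbb Z$, into dyadic intervals of length $\varrho2^j$, called top intervals. Let $\mathcal I$ be the family of all their dyadic subintervals. For $I=[a,b)\in\mathcal I$ put $I^*=[a-2|I|,b+2|I|]\subset[a/2,2a]$ and
\begin{gather*}
\Phi_I=\sup_{t\in I}g_t,\qquad R_I=\int_1^2g_{b+\theta|I|}\,d\theta,\qquad Y_I=Y_I[g]=\int_1^2\max\{g_{a-\theta|I|},g_{b+\theta|I|}\}\,d\theta,\\
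\omega_I=\frac1{|I|}\int_{I^*}\int_0^{32|I|}\big(|\HH_\tau\LL g_r|+|T_\tau\LL_0g_r|\big)\,d\tau\,dr .
\end{gather*}
The inner integral in $\omega_I$ bounds $|\HH_\tau g_r-g_r|$ and $|T_\tau g_r-g_r|$ for all $\tau\le32|I|$. In particular, by \eqref{en},
\begin{equation}\label{YR}
Y_I\le R_I+\omega_I .
\end{equation}
We need three estimates, for $0<\eta\le1$:
\begin{gather}
\sum_{I\in\mathcal I}\sum_{J=I',I''}(Y_J[g^\eta]-Y_I[g^\eta])_+\le C\TV(g^\eta),\label{A}\\
\sum_{I\in\mathcal I}\int\E\big(3|I|^{1/2}|\nabla_0Y_I|\,|\mathsf n|-\eta\big)_+d\gamma\le C\|f\|_1/\eta,\label{B}\\
\sum_{I\in\mathcal I}\gamma(\omega_I>\eta)\le C\|f\|_1/\eta^2 .\label{C}
\end{gather}

By the layer cake and coarea formulas, it is enough to prove \eqref{A} with $g^\eta$ replaced by the indicator of a finite union $S$ of intervals. For each $\theta$, the two times used in $Y_J$ lie between the two used in $Y_I$. So the integrand of $Y_J$ can exceed that of $Y_I$ only if one of its times lies in a component $P$ of $S$ contained in $I^*$. Hence $(Y_J-Y_I)_+\le2\sum_{P\subset I^*}|P|/|I|$. For each $P$ the sum of $|P|/|I|$ over $I^*\supset P$ is bounded, and the number of components that occur is at most $\TV(\one_S)$. This proves \eqref{A}.

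For \eqref{B}, note that $|\nabla_0Y_I|\le|I|^{-1}\int_{I^*}|\nabla_0g_r|\,dr$. Now use Jensen's inequality, the bounded overlap of the $I^*$ of a given length, \eqref{en}, and the bound $\sum_{\ell\in2^{\mathbb Z}}\ell^{-1}(\sqrt\ell\,x-\eta)_+\le Cx^2/\eta$.

For \eqref{C}, write $\LL g_r=\nabla_0^*V$ as in \eqref{form}. By \eqref{grad} the sublinear operator $\Omega_\ell V=\int_0^{32\ell}|\HH_\tau\nabla_0^*V|\,d\tau$ has norm at most $C\sqrt\ell$ on $L^1$ and on $L^4$. Splitting $V$ at height $\eta/\sqrt\ell$ gives
$$
\sum_{\ell\in2^{\mathbb Z}}\frac1\ell\int(\Omega_\ell V-\eta)_+d\gamma\le C\int\sum_{\ell\in2^{\mathbb Z}}\Big(\frac{|V|}{\sqrt\ell}\one_{\{\sqrt\ell|V|>\eta\}}+\frac{\ell|V|^4}{\eta^3}\one_{\{\sqrt\ell|V|\le\eta\}}\Big)d\gamma\le\frac{C\DD(g_r)}\eta .
$$
The same holds for $T_\tau$ and $\LL_0$. Jensen's inequality and \eqref{en} yield $\sum_I\int(\omega_I-\eta/2)_+d\gamma\le C\|f\|_1/\eta$, which implies \eqref{C}.

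\subsection{About the jumps at large scales}
For $r\in2^{\mathbb Z}$ and $2r\le t<4r$, put $h_t=\HH_{t-r}g_r$ and $w_t=g_t-h_t\ge0$. We claim that
\begin{equation}\label{coarse}
\int_0^\infty\|w_t\|_1\frac{dt}t+\sup_{\lambda>0}\lambda^2\int N_\lambda(h)\,d\gamma\le C\|f\|_1 .
\end{equation}
Since $\|w_t\|_1\le\|g_{4r}\|_1-\|g_r\|_1$, both the first term and $\sum_r\|w_{2r}\|_1$ are at most $2\|f\|_1$. For the second term we separate short and long jumps, as in \cite{JSW}. By \eqref{grad},
$$
r\DD(h_{2r})\le C\int_0^r\DD(\HH_\tau g_r)\,d\tau\le C\big(\|g_r\|_2^2-\|g_{2r}\|_2^2+2\|w_{2r}\|_1\big),
$$
so $\sum_rr\DD(h_{2r})\le C\|f\|_1$. The variation $v_r=\int_{2r}^{4r}|\partial_th_t|\,dt$ satisfies $\|v_r\|_2^2\le Cr\DD(h_{2r})$, again by \eqref{grad}.

Let $\widetilde X$ be the stationary process with transition semigroup $\HH_t$. Put $z_r=g_{2r}(\widetilde X_{-2r})$ and $z_r'=h_{2r}(\widetilde X_0)-z_r$. By \eqref{form} and \eqref{grad},
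$$
\E|z_r'|^2\le4\langle h_{2r}-\HH_{2r}h_{2r},h_{2r}\rangle+2\|w_{2r}\|_1\le Cr\DD(h_{2r})+2\|w_{2r}\|_1 .
$$
At the point $\widetilde X_0$ we have $N_\lambda(h)\le N_{\lambda/5}(z)+C\lambda^{-2}\sum_r(v_r^2+|z_r'|^2)$.

It remains to bound $N_\lambda(z)$. By \eqref{en}, $z_r$ is a $[0,1]$-valued supermartingale as $r$ decreases, with mean at most $\|f\|_1$. On a finite range of indices, sample it each time it has moved by more than $\lambda/2$ from the previous sample. The sampled supermartingale $(z^{(i)})_{i=0}^n$ satisfies
$$
\E\sum_i(z^{(i+1)}-z^{(i)})^2\le\E(z^{(n)})^2+2\E(z^{(0)}-z^{(n)})\le2\|f\|_1 .
$$
Hence $\lambda^2\E N_\lambda(z)\le8\|f\|_1$, and \eqref{coarse} is proved.

\subsection{About the jumps at small scales}
Fix a finite set of times. For each $y$ choose measurably a largest family of pairs $(s,t)$ from this set, with disjoint intervals $[s,t)$ and $g_s(y)-g_t(y)>\epsilon$. The mass of a class of pairs is the integral, in $\gamma$, of their number. By monotone convergence it suffices to bound the total mass uniformly in the finite set.

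For a pair $(s,t)$ let $I_0$ be the largest interval of $\mathcal I$ with $s\in I_0$ and $4|I_0|\le t-s$. The chain of the pair consists of the dyadic $I\subseteq I_0$ containing $s$. For fixed $y$, different pairs have disjoint chains.

We first discard the pairs whose chain contains an interval with $\omega_I(y)>\epsilon/20$. By \eqref{C} their mass is at most $C\epsilon^{-2}\|f\|_1$.

Next we discard the pairs with $R_{I_0}>g_s-3\epsilon/4$. For such a pair $t-s\ge32|I_0|$, since otherwise \eqref{en} gives $R_{I_0}\le g_t+\omega_{I_0}$. So $I_0=[a,b)$ is a top interval. Either the mean of $w$ over $[b+|I_0|,b+2|I_0|]$ exceeds $\epsilon/8$, or some $r$ in this subinterval of $(s,t)$ satisfies $h_r>g_s-7\epsilon/8>h_t+\epsilon/8$. As $|I_0|$ is comparable to $\epsilon a$, \eqref{coarse} bounds the mass in both cases by $C\epsilon^{-2}\|f\|_1$.

For each remaining pair let $I_1\subsetneq I_0$ be the largest interval of its chain with $R_{I_1}>g_s-\epsilon/4$. It exists by continuity. Call $I$ active for the pair if $I_1\subsetneq I\subseteq I_0$. By \eqref{YR},
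\begin{equation}\label{act}
Y_I\le g_s-\epsilon/5\quad\text{if $I$ is active.}
\end{equation}
By monotone convergence we may keep only the pairs with $|I_1|\ge\ell_*$, where $\ell_*$ is an arbitrarily small power of two. Then only finitely many triples $\alpha=(s,I_0,I_1)$ occur. Let $E_\alpha$ be the set of $y$ at which $\alpha$ occurs, and let $n=\sum_\alpha\gamma(E_\alpha)\le\epsilon^{-2}\mathcal V$. We shall show that
\begin{equation}\label{n}
\epsilon^2n\le C(\|f\|_1\mathcal V)^{1/2}.
\end{equation}
This gives $\mathcal V\le C\|f\|_1+C(\|f\|_1\mathcal V)^{1/2}$, and hence \eqref{main}.

\subsubsection{About the test function}
Write $s_\alpha=s$ and $\ell_\alpha^i=|I_i|$. Put $r_\alpha^i=\sup I_i+\theta\ell_\alpha^i$ for $i=0,1$ and $1\le\theta\le2$. Then $r_\alpha^1\le r_\alpha^0$ and $\ell_\alpha^i\le r_\alpha^i-s_\alpha\le3\ell_\alpha^i$. Let $\Av$ denote the average over $\theta$, uniform in $[1,2]$, and over an independent $\vartheta$ with a fixed smooth density supported in $[2,4]$. On $E_\alpha$,
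$$
\Av\big(T_{\vartheta(r_\alpha^1-s_\alpha)}g_{r_\alpha^1}-T_{\vartheta(r_\alpha^0-s_\alpha)}g_{r_\alpha^0}\big)\ge R_{I_1}-R_{I_0}-\omega_{I_1}-\omega_{I_0}\ge2\epsilon/5 .
$$
Also $-\partial_r\big(T_{\vartheta(r-s)}g_r\big)\le T_{\vartheta(r-s)}(\vartheta\LL_0+\LL)g_r$. Define
$$
\phi_r=\sum_\alpha\one_{[r_\alpha^1,r_\alpha^0]}(r)\,T_{\vartheta(r-s_\alpha)}\one_{E_\alpha},\qquad\mathcal Z=\Av\int_0^\infty\DD(\phi_r)\,dr .
$$
By \eqref{form} and \eqref{en},
$$
\frac{2\epsilon n}5\le\Av\int_0^\infty\langle(\vartheta\LL_0+\LL)g_r,\phi_r\rangle\,dr\le C(\|f\|_1\mathcal Z)^{1/2}.
$$
So \eqref{n} reduces to
\begin{equation}\label{Z}
\mathcal Z\le C\epsilon^{-2}\mathcal V .
\end{equation}

Expand $\DD(\phi_r)$ and integrate in $r$. Two triples $\alpha,\beta$ interact only if their time intervals overlap, which requires $|s_\alpha-s_\beta|\le3\max\{\ell_\alpha^0,\ell_\beta^0\}$. They then contribute
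$$
(2\vartheta)^{-1}\langle\one_{E_\alpha},(T_{\vartheta x_1}-T_{\vartheta x_2})\one_{E_\beta}\rangle,
$$
where $x_1\le x_2$ are the values of $2r-s_\alpha-s_\beta$ at the ends of the overlap. With $x=\max\{|s_\alpha-s_\beta|,\ell_\alpha^1,\ell_\beta^1\}$ we have $x\le x_1\le7x$ and $x_2-x_1\le6\min\{\ell_\alpha^0,\ell_\beta^0\}$. If $x_2\le2x_1$ we use the smoothness of the density of $\vartheta$, and otherwise we drop the negative term. The averaged contribution is thus at most
$$
C\min\Big\{1,\frac{\ell_\alpha^0}x,\frac{\ell_\beta^0}x\Big\}\int_{2x}^{56x}\langle\one_{E_\alpha},T_\tau\one_{E_\beta}\rangle\frac{d\tau}\tau .
$$
For each $y$ the intervals $[s_\alpha,s_\alpha+4\ell_\alpha^0)$ with $y\in E_\alpha$ are disjoint. Hence, for all $s_0$ and $x_0>0$,
\begin{equation}\label{pack}
\sum_{|s_\alpha-s_0|\le4x_0}\min\{1,\ell_\alpha^0/x_0\}\one_{E_\alpha}\le C .
\end{equation}
We distinguish three cases.

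{\bf (i)} Suppose $|s_\alpha-s_\beta|\le4\max\{\ell_\alpha^1,\ell_\beta^1\}$, and by symmetry $\ell_\alpha^1\le\ell_\beta^1$. Then $x$ is comparable to $\ell_\beta^1$. Summing first in $\alpha$ with \eqref{pack} gives a total of at most $Cn$.

{\bf (ii)} Suppose (i) fails and $\min\{\ell_\alpha^0,\ell_\beta^0\}<x$, and by symmetry $\ell_\beta^0\le\ell_\alpha^0$. Then $\ell_\alpha^0\ge x/3$. By \eqref{pack}, the $\alpha$ with $2^i\ell_\beta^0<x\le2^{i+1}\ell_\beta^0$ contribute at most $C2^{-i}\gamma(E_\beta)$. The total is again at most $Cn$.

{\bf (iii)} In the remaining case $4\max\{\ell_\alpha^1,\ell_\beta^1\}<|s_\alpha-s_\beta|\le\min\{\ell_\alpha^0,\ell_\beta^0\}$. For dyadic intervals of equal length, write $J\simeq L$ if they are equal or adjacent. Write $J\sim L$ if this holds for their parents but not for them. There are $J\sim L$ with $s_\alpha\in J$ and $s_\beta\in L$. Since $|J|<x<4|J|$, both are active.

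Let $F_J$ be the indicator of the set of $y$ at which $J$ is active for some pair. We have proved that
$$
\mathcal Z\le Cn+C\sup_{2\le\sigma\le224}\sum_{J\sim L}\langle F_J,T_{\sigma|J|}F_L\rangle .
$$
The active intervals of a pair are consecutive in its chain, so $\sum_J\|F_J-F_{J'}-F_{J''}\|_1\le2n$, the sum running over all dyadic intervals. Express the pairs $J\sim L$ as the children of $\simeq$-related parents minus the pairs $J\simeq L$. Summing over generations gives
\begin{align*}
\sum_{J\sim L}\langle F_J,T_{\sigma|J|}F_L\rangle&\le Cn+\sum_{J\simeq L}\langle F_J,(T_{\sigma|J|/2}-T_{\sigma|J|})F_L\rangle\\
&\le Cn+C\sum_J\langle F_J,(T_{|J|}-T_{2|J|})F_J\rangle\le Cn+C\sum_J\langle F_{J'},T_{|J|}F_{J''}\rangle .
\end{align*}
The second step uses the Cauchy--Schwarz inequality and the spectral bound $0\le T_{\sigma\ell/2}-T_{\sigma\ell}\le\frac\sigma2(T_\ell-T_{2\ell})$. The third is another telescoping. Therefore
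\begin{equation}\label{sib}
\mathcal Z\le Cn+C\sum_J\langle F_{J'},T_{|J|}F_{J''}\rangle .
\end{equation}

\subsubsection{About the use of Proposition \ref{P}}
Put $\fe=\epsilon/20$. For integers $0\le i\le1/\fe$ define
$$
\Phi_I^i=\Phi_I/\fe-i,\qquad Y_I^i=\min\{1,(Y_I/\fe-i)_+\}.
$$
Let $O_I'(i)$ and $O_I''(i)$ be the corresponding sets in Proposition \ref{P}.

The $J$-th term of \eqref{sib} is the probability that $J'$ is active at $y'$ and $J''$ is active at $y''$, where $y',y''$ are conditionally independent copies of $X_0$ given $X_{-|J|/2}$. The cases in which $J'$ or $J''$ is the interval $I_0$ of its pair contribute at most $2n$ in all. In the other cases $J$ is active for both pairs, and \eqref{act} gives
$$
\Phi_{J'}(y')\ge Y_J(y')+4\fe,\qquad\Phi_{J''}(y'')\ge Y_J(y'')+4\fe .
$$
By \eqref{pis} and \eqref{B}, $\sum_{J\in\mathcal I}\mathbb P(|Y_J(y')-Y_J(y'')|>\fe)\le C\epsilon^{-2}\|f\|_1$. Outside these events, $i=\lceil\max\{Y_J(y'),Y_J(y'')\}/\fe\rceil$ satisfies $y'\in O_J'(i)$ and $y''\in O_J''(i)$. Thus
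\begin{equation}\label{bands}
\mathcal Z\le C\epsilon^{-2}\mathcal V+C\sum_i\sum_J\langle\one_{O_J'(i)},T_{|J|}\one_{O_J''(i)}\rangle .
\end{equation}
Here $J$ runs over the non-leaves of finitely many trees, rooted at top intervals and with leaves of length $\ell_*$.

We apply Proposition \ref{P} to each $i$ and each tree. Hypothesis (H1) follows from \eqref{mid}, with $C_0$ depending only on $\kappa$, because $|I_*|\le\epsilon t$ for $t\in I_*$.

For (H2), when $\eta$ is a power of two, let $Y_I^{i,\eta}$ be defined as $Y_I^i$ with $g^{\eta\fe}$ in place of $g$. For other $\eta$ use the next smaller power of two. Then (H2) and (H3) hold with any
$$
M>\sum_{I\text{ leaf}}\gamma(\Phi_I^i>3/2,\ Y_I^i<1/2)+4\sum_{\eta=1,\frac12,\frac14,\dots}\eta^2\sum_I\E\alpha_I^{i,\eta}.
$$

We sum the right-hand side over $i$ and over the trees. We have $\sum_i(Y_J^{i,\eta}-Y_I^{i,\eta})_+\le\fe^{-1}(Y_J[g^{\eta\fe}]-Y_I[g^{\eta\fe}])_+$. Almost everywhere at most one of the gradients $\nabla_0Y_I^i$ is nonzero, and it equals $\nabla_0Y_I/\fe$. So \eqref{A}, \eqref{tv}, \eqref{pis} and \eqref{B} give
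$$
\sum_i\sum_I\E\alpha_I^{i,\eta}\le C\eta^{-1}\epsilon^{-2}\mathcal V .
$$
For a leaf $I$, the number of $i$ with $\Phi_I^i>3/2$ and $Y_I^i<1/2$ is zero unless $\Phi_I-Y_I>\fe$, and then it is at most $(\Phi_I-Y_I)/\fe$. It is therefore at most $2/\fe$ times the variation of $g^{\fe/4}$ on $I^*$. These $I^*$ have bounded overlap, so by \eqref{tv} the leaves contribute at most $C\epsilon^{-2}\mathcal V$.

Thus the constants $M$ can be chosen with sum at most $C\epsilon^{-2}\mathcal V$. Proposition \ref{P} and \eqref{bands} give \eqref{Z}, and Theorem \ref{T1} is proved.

\section{Proof of Theorem \ref{T2}}\label{S4}

As in Section \ref{S3}, it suffices to consider $0\le f\in C_c^\infty(\R^d)$. The estimate for $\HH_*$ is contained in \eqref{fin}. On $\{\HH_*f\le1\}$, sorting the increments by size gives
$$
V_\rho(\HH f)^\rho\le\sum_{j\ge0}2^{-j\rho}N_{2^{-j-1}}(\HH f).
$$
By \eqref{fin}, $\gamma(V_\rho(\HH f)>1)\le C\big(1+\sum_{j\ge0}2^{-j(\rho-2)}\big)\|f\|_1$. Homogeneity gives the weak type $(1,1)$.

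Now let $f\in L^1$. At every point where $\HH_*f$ is finite we have, as in \cite{ABFQR},
$$
t^k\partial_t^kP_t^\nu f=\frac2{\Gamma(\nu)}\int_0^\infty s^{k-1}\partial_s^k(s^{2\nu}e^{-s^2})\,\HH_{t^2/4s^2}f\,ds .
$$
The weight is integrable, and $V_\rho$ is invariant under increasing changes of time. So $V_\rho(\{t^k\partial_t^kP_t^\nu f\}_{t>0})\le C_{k,\nu}V_\rho(\HH f)$ almost everywhere.

Finally take $Q=I$ and $B=-\delta I$, so that $\kappa=1$ and $\gamma_\infty$ is a multiple of $e^{-\delta|x|^2}dx$. The normalizing factor cancels in weak type $(1,1)$ inequalities. For $f\in L^1(\R^d,dx)$ we have $\HH_tf(x)\to\mathbb W_tf(x)$ as $\delta\to0^+$, for all $t$ and $x$. Lower semicontinuity and Fatou's lemma give the jump, variation and maximal inequalities for $\mathbb W_t$. The subordination argument is unchanged.

\section{Proof of Theorem \ref{T3}}\label{S5}

Suppose that $\kappa<\infty$. Choose increasing finite-dimensional subspaces $H_n$ of the domain of $A$ whose union is a core, with orthogonal projections $\Pi_n$. Put $A_n=\Pi_nA|_{H_n}+1/n$. The symmetric part of $A_n$ is positive definite, and its sector constant is at most $\kappa$. So $\Gamma(e^{-tA_n})$ is one of the semigroups of Section \ref{S2}, with parameter at most $\kappa$.

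By the Trotter--Kato theorem, $e^{-tA_n}\Pi_n\to e^{-tA}$ strongly. Hence $\Gamma(e^{-tA_n})\Gamma(\Pi_n)f\to\HH_tf$ in $L^1(\gamma)$. Along a subsequence the convergence holds almost everywhere for all rational $t$. Since $\Gamma(\Pi_n)$ is a conditional expectation, Theorems \ref{T1} and \ref{T2} and Fatou's lemma prove the first assertion.

For the lower bound, let $\mathsf M=\|\HH_*\|_{L^1\to L^{1,\infty}}\ge1$. Let $N\ge3$ be an integer with $32\pi N^3<\sqrt{\kappa^2-1}$. It suffices to show that $\mathsf M\ge N/32$. There is a complex unit vector $h$ with $\langle Ah,h\rangle=a-ib$, where $b>32\pi N^3a\ge0$. Let $F$ be the unit vector of the $n$-th complex chaos corresponding to $h^{\otimes n}$. Then
$$
\langle\HH_{s/n}F,F\rangle=\langle e^{-sA/n}h,h\rangle^n\longrightarrow e^{-as+ibs},\quad n\to\infty.
$$
Put $z_j=e^{2\pi ij/N}$, $1\le j\le N$, and
$$
\mathcal E(x)^2=\sum_{j=1}^N\HH_{t_j}\big(|F-z_jF(x)|^2\big)(x).
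$$
The $j$-th term has integral $2-2\operatorname{Re}(\bar z_j\langle\HH_{t_j}F,F\rangle)$. For $t_j=2\pi j/(Nbn)$ its limit is at most $4\pi a/b<(8N^3)^{-1}$. So we can fix a large $n$ and rational $t_j$ such that $\|\mathcal E\|_2^2\le(8N^2)^{-1}$.

Let $r>0$. By averaging over directions we find a sector $S\subset\mathbb C$ of half-angle $6/N$ such that $E_r=\{|F|>r/2,\ F\in S\}$ has measure at most $\frac2N\gamma(|F|>r/2)$. Suppose that $|F(x)|>r$ and $\mathcal E(x)\le r/(2N)$. Choose $j$ such that $z_jF(x)$ makes an angle at most $\pi/N$ with the axis of $S$. Every $y$ with $|F(y)-z_jF(x)|\le r/N$ lies in $E_r$, so Chebyshev's inequality gives $\HH_{t_j}\one_{E_r}(x)\ge3/4$. Therefore
$$
\gamma(|F|>r)\le\gamma\Big(\mathcal E>\frac r{2N}\Big)+\frac{4\mathsf M}N\gamma(|F|>r/2).
$$
Integrating against $2r\,dr$ yields $1\le\frac12+16\mathsf M/N$, as required.

Finally, each of the other two inequalities implies the maximal one. Indeed, $\HH_*f\le|\HH_1f|+V_\rho(\HH f)$, and $\{\HH_*f>2\lambda\}\subset\{|\HH_1f|>\lambda\}\cup\{N_\lambda(\HH f)\ge1\}$. So each of the three forces $\kappa<\infty$.

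\end{document}
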